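\documentclass[a4paper,twoside,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Norm}{\mathrm{N}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\lp}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ok}{\overline{\kappa}}
\newcommand{\oo}{\overline{\omega}}
\newcommand{\rs}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
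\newtheorem{prop}[lemma]{Proposition}

\title{\sffamily\bfseries On the $32$-rank of class groups of $\Q(\sqrt{-qp})$ for primes $p\equiv 3\bmod 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be $2$ or a prime congruent to $1$ modulo $8$. We show that the $32$-rank of the class group of $\Q(\sqrt{-qp})$, for primes $p\equiv 3\bmod 4$, is governed by a quartic spin symbol in a fixed non-normal quartic field, and we prove unconditionally that this symbol is equidistributed. It follows that $32$ divides the class number for one sixteenth of these primes.
\end{abstract}

\section{Introduction}
In a \textit{thin} family of quadratic fields, where a single prime factor of the discriminant varies, the distribution of the $2$-part of the class group has been determined one power of $2$ at a time. The $4$-rank and the $8$-rank depend only on the splitting of the prime in a fixed number field \cite{Redei, Ste}. The $16$-rank was reached by Milovic \cite{Milovic} for $\Q(\sqrt{-2p})$ with $p\equiv 3\bmod 4$, by Koymans and Milovic \cite{KM} for $\Q(\sqrt{-2p})$ with $p\equiv 1\bmod 4$, by Koymans \cite{Koymans} for $\Q(\sqrt{-p})$, and by Piccolo \cite{Piccolo} for $\Q(\sqrt{-qp})$ with $p\equiv 1\bmod 4$ and seven primes $q\equiv 3\bmod 4$. These works turn a criterion of the kind found by Leonard and Williams \cite{LW82, LW83} into a \textit{spin symbol}, and then apply Vinogradov's method in the form given to it by Friedlander, Iwaniec, Mazur, and Rubin \cite{FIMR}. As far as we know, the density of the $32$-rank has not been determined in any thin family. In this paper we determine it in infinitely many.

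Throughout, $q$ is fixed and is either $2$ or a prime congruent to $1$ modulo $8$. For a prime $p\equiv 3\bmod 4$, let $h(-qp)$ be the class number of $\Q(\sqrt{-qp})$. By genus theory the $2$-part of the class group is cyclic and non-trivial. For $k\geq 1$ put
\[
\pi_k(X):=\#\{p\leq X:\ p\equiv 3\bmod 4,\ 2^k\mid h(-qp)\},\qquad \delta_q(2^k):=\lim_{X\to\infty}\frac{\pi_k(X)}{\pi_1(X)}.
\]
The Cohen--Lenstra philosophy predicts that $\delta_q(2^k)=2^{1-k}$ for all $k$; for $q=2$ this is \cite[Conjecture 1]{Milovic}. It is classical (see \cite{Kaplan, LW83}) that $4\mid h(-qp)$ if and only if $p$ splits in $\Q(\sqrt q)$, and that
\begin{equation}\label{eight}
8\mid h(-qp)\Longleftrightarrow
\begin{cases}
p\equiv 15\bmod 16 & \text{if } q=2,\\
-p\text{ is a fourth power modulo } q & \text{if $q$ is odd.}
\end{cases}
\end{equation}
So the prediction holds for $k\leq 3$. Milovic's theorem is the case $q=2$, $k=4$. We prove

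\begin{theorem}\label{mainThm}
Let $q$ be $2$ or a prime congruent to $1$ modulo $8$. For all $X\geq 2$ we have
\[
\pi_4(X)=\frac12\pi_3(X)+O\left(X^{1-\frac{1}{400000}}\right),\qquad
\pi_5(X)=\frac14\pi_3(X)+O\left(X^{1-\frac{1}{400000}}\right),
\]
where the implied constants depend only on $q$. In particular, $\delta_q(16)=\frac18$ and $\delta_q(32)=\frac1{16}$.
\end{theorem}

\begin{corollary}
For $1\leq k\leq 4$, the primes $p$ for which the $2$-part of the class group of $\Q(\sqrt{-qp})$ has order exactly $2^k$ have density $2^{-k}$ among the primes $p\equiv 3\bmod 4$.
\end{corollary}

For $q=2$, Theorem~\ref{mainThm} says that $3.125\%$ of all primes satisfy $p\equiv 3\bmod 4$ and $32\mid h(-2p)$. The proportion reported in \cite{Milovic} for $p<10^6$ is $3.16\%$. For odd $q$, even the statement about the $16$-rank appears to be new.

The proof has an algebraic and an analytic half. Suppose that $8\mid h(-qp)$. Then divisibility by $32$ is decided by the value of a class group character of order $8$ on a class of order $4$. To write down such a character one has to solve a conic depending on $p$, and a solution of this kind is of no use in a sieve. We show that the character is the product of an explicit quartic character, a Dirichlet character of the norm, and an unknown quadratic character, and that Hilbert reciprocity removes the last two from the value we need. What remains is a single quartic residue symbol attached to a prime above $p$ in a fixed quartic field $M$. For $q=2$ the normal closure of $M$ is $\Q(\zeta_8,\sqrt{1+i})$, which also underlies the treatment of the $16$-rank of $\Q(\sqrt{-p})$ in \cite{BH, KMPell}.

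Restricting this symbol to lines, as in \cite{FIMR}, gives character sums of modulus $Q$ and length $Q^{1/4}$, which Burgess's bound just fails to cover. In \cite{KM} the same difficulty is overcome by lowering the modulus, but our modulus does not drop. We instead cover the lattice $\Z^4$ almost evenly by its rank two sublattices of small determinant. On each of them the symbol is a Dirichlet character evaluated at a linear form, and Burgess's amplification then has room to spare. (For Burgess's method over two-dimensional progressions to a prime modulus, see Chang \cite{Chang}.)

We do not treat $p\equiv 1\bmod 4$, $q\equiv 5\bmod 8$, or the $64$-rank. Smith \cite{Smith} has determined the distribution of all $2$-power ranks in the family of all imaginary quadratic fields, but his method uses discriminants with many prime factors. Cohn and Lagarias \cite{CL} conjectured that every $2$-power rank in a thin family has a governing field; this is refuted in \cite{KMJoint} under a conjecture on short character sums, which we do not need.

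\section{Encoding the $32$-rank into sequences $\{a_\nn\}_\nn$}\label{sEncode}
If $q=2$, let $\kappa=1+i$. Otherwise let $\kappa$ be a Gaussian prime of norm $q$ with $\kappa\equiv 1\bmod 4$. Fix $\sqrt\kappa\in\mathbb{C}$, and let $\sqrt{\ok}$ be its complex conjugate, so that $\sqrt q=\sqrt\kappa\sqrt{\ok}$. Put
\[
L:=\Q(\sqrt\kappa,\sqrt{\ok}),\qquad L_0:=\Q(\sqrt{\ok}),\qquad M:=L\cap\mathbb{R},\qquad K:=\Q(\sqrt q).
\]
Both $L$ and $L_0$ contain $i$. The extension $L/\Q$ is dihedral of degree $8$ and unramified at all primes $\ell\nmid 2q$. Let $c$ be complex conjugation, let $\tau$ generate $\mathrm{Gal}(L/L_0)$, and let $\sigma=c\tau c$. Thus $\tau$ changes the sign of $\sqrt\kappa$ only, and $\sigma$ changes the sign of $\sqrt{\ok}$ only.

The elements of the quartic field $M$ can be written uniquely as
\begin{equation}\label{coords}
\alpha=w_0+w_1\sqrt q+\omega\sqrt\kappa+\oo\sqrt{\ok},\qquad w_0,w_1\in\Q,\quad \omega\in\Q(i).
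\end{equation}
Those with $w_0,w_1\in\Z$ and $\omega\in\Z[i]$ form an order $R$. We have $\alpha=U+V\sqrt\kappa$, where
\[
U=U(\alpha):=w_0+\oo\sqrt{\ok},\qquad V=V(\alpha):=\omega+w_1\sqrt{\ok}
\]
lie in $L_0$. Let $G:=1+16qR$. For $\alpha\in G$ we define the \textit{spin}
\[
[\alpha]:=\rs{V}{U}_{L_0}\in\{0,\pm1,\pm i\},
\]
where $(\cdot/\cdot)_{L_0}$ is the quartic residue symbol in $L_0$. It is non-zero exactly when $\alpha$ and $\tau(\alpha)$ are coprime. In Section~\ref{sKubota} we prove that, for $\alpha,\beta\in G$,
\begin{equation}\label{twisted}
[\alpha\beta]=[\alpha][\beta]\rs{\alpha}{\tau(\beta)}_L,\qquad \rs{\alpha}{\tau(\beta)}_L=\rs{\beta}{\tau(\alpha)}_L.
\end{equation}

Let $F_0:=16q[\OO_M:R]$, so that $1+F_0\OO_M\subset G$. By \eqref{twisted}, the spin is a character of finite order on the units congruent to $1$ modulo $F_0$. By Chevalley's theorem \cite{Chevalley}, every subgroup of finite index in $\OO_M^\times$ contains a congruence subgroup. We can therefore fix a multiple $F_1$ of $F_0$ such that $[u]=1$ for all units $u\equiv 1\bmod F_1$. If an integral ideal $\nn$ has a generator $\alpha\equiv 1\bmod F_1$, then $[\nn]:=[\alpha]$ is well-defined, again by \eqref{twisted}.

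Call a pair $(\bb,\CC)$ \textit{admissible} if
\begin{itemize}
\item $\bb$ is a power of a degree one prime of $M$ not dividing $F_1$,
\item $\CC$ is a narrow ray class of $M$ modulo some multiple $F$ of $F_1\Norm\bb$, and
\item $\bb\nn$ has a generator congruent to $1$ modulo $F_1$ for all integral $\nn\in\CC$.
\end{itemize}
Given such a pair, an exponent $j\in\{1,2,3\}$, and a multiple $F'$ of $F$, we define a sequence indexed by the non-zero ideals of $\OO_M$ by
\begin{equation}\label{defan}
a_\nn:=\begin{cases}[\bb\nn]^j&\text{if $\nn\in\CC$ and $\nn$ is coprime to $F'$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $\PP$ be the set of degree one primes of $M$ lying above the primes $p\equiv3\bmod 4$ with $8\mid h(-qp)$. Such a $p$ is inert in $\Q(i)$ and splits in $K$, so its Frobenius in $L$ is conjugate to $c$. Hence exactly two members of $\PP$ lie above it. Our criterion is as follows.

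\begin{prop}\label{crit}
Up to finitely many primes, $\PP$ is the disjoint union of the sets of degree one primes in finitely many narrow ray classes $\CC$ with the following property. There are an ideal $\bb$ with $(\bb,\CC)$ admissible and a constant $\zeta\in\{\pm1,\pm i\}$ such that, for all but finitely many $\pp\in\CC\cap\PP$ and $p=\Norm\pp$,
\[
\zeta\cdot[\bb\pp]=\begin{cases}
1&\text{if }32\mid h(-qp),\\
-1&\text{if }16\mid h(-qp)\text{ but }32\nmid h(-qp),\\
\pm i&\text{if }16\nmid h(-qp).
\end{cases}
\]
\end{prop}

\section{Prerequisites}
Implied constants may depend on $q$, on $\epsilon$, and on the data defining \eqref{defan}.

\subsection{Quartic residue symbols}\label{sSymbols}
Let $k$ be a number field containing $i$, and let $S$ be a finite set of rational primes containing $2$. For $a,b\in\OO_k[1/S]$ with $b\neq0$, let $(a/b)_k$ be the product of the quartic residue symbols $(a/\pp)^{v_\pp(b)}$ over the primes $\pp$ not above $S$. The set $S$ will be clear from the context, and coprimality refers to $\OO_k[1/S]$. We normalize the quartic Hilbert symbols by $(a,b)_v=(a/v)^{v(b)}$ for odd $v$ and units $a$. The product formula gives, for non-zero coprime $a$ and $b$,
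\begin{equation}\label{recip}
\rs{b}{a}_k=\rs{a}{b}_k\prod_{v\mid S}(a,b)_v.
\end{equation}
If $k'/k$ is a finite extension, $a\in\OO_k[1/S]$, and $b\in\OO_{k'}[1/S]$, then
\begin{equation}\label{normrule}
\rs{a}{b}_{k'}=\rs{a}{\Norm_{k'/k}b}_k.
\end{equation}
If $k_0$ is $\Q$ or $K$, and $a,b\in\OO_{k_0}[1/S]$ are coprime, then
\begin{equation}\label{lower}
\rs{a}{b}_{k_0(i)}=1.
\end{equation}
Indeed, a prime of $k_0$ that splits in $k_0(i)$ contributes two complex conjugate values, and modulo an inert prime every element of $\OO_{k_0}$ is a fourth power. This is a case of the field lowering of \cite[Section 3.2]{KM}.

\begin{lemma}\label{degone}
Let $\lp$ be a degree one prime of $M$ above $\ell\nmid2q$. Then $\lp\OO_L$ is coprime to $\tau(\lp\OO_L)$, and the character $z\mapsto(z/\tau(\lp\OO_L))_L$ has order $4$ on $(\OO_M/\ell)^\times$.
\end{lemma}
\begin{proof}
The primes of $L$ above $\lp$ are $\mathfrak L$ and $c\mathfrak L$, and their decomposition group lies in $\langle c\rangle$. As $\tau\notin\langle c\rangle$, the first claim follows. If the decomposition group is trivial, then $\tau\mathfrak L$ and $\tau c\mathfrak L$ lie above different primes of $M$, because $c\tau\neq\tau c$. Otherwise $\mathfrak L=c\mathfrak L$, and the decomposition group $\langle\tau c\tau\rangle$ of $\tau\mathfrak L$ meets $\mathrm{Gal}(L/M)$ trivially. In both cases $\OO_M$ surjects onto $\OO_L/\tau(\lp\OO_L)$, which gives the second claim.
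\end{proof}

\subsection{Comparing two symbols}\label{sKubota}
The next lemma is a form of the computation behind Kubota's homomorphism \cite{Kubota}.

\begin{lemma}\label{kubota}
Let $(U,V)$ and $(U',V')$ be coprime pairs in $\OO_k[1/S]$ with $UU'\neq0$ and $\gamma:=UV'-U'V\neq0$. Suppose that $U/U'$ is a fourth power at every place above $S$. For each prime $\pp\mid\gamma$ not above $S$, define the unit $\lambda_\pp$ modulo $\pp$ by $(U,V)\equiv\lambda_\pp(U',V')\bmod\pp$. Then
\[
\rs{V}{U}_k=\rs{V'}{U'}_k\prod_{\pp\mid\gamma}\rs{\lambda_\pp}{\pp}^{v_\pp(\gamma)}.
\]
\end{lemma}
\begin{proof}
Replace $U$ and $U'$ by $U+tV$ and $U'+tV'$, where $t\in\OO_k$ is divisible by a high power of every prime in $S$. This changes neither $\gamma$ nor the $\lambda_\pp$, and by \eqref{recip} it does not change the two symbols. By the Chinese remainder theorem we may thus assume that $U$ is coprime to $\gamma$. Then $U$, $U'$, and $\gamma$ are pairwise coprime, $\lambda_\pp\equiv U/U'$, and
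\[
\rs{V}{U}=\rs{-\gamma}{U}\rs{U'}{U}^{-1},\qquad \rs{V'}{U'}=\rs{\gamma}{U'}\rs{U}{U'}^{-1}.
\]
For $v\mid S$ we have $(U',U)_v=(U,-1)_v$ and $(U,\gamma)_v=(U',\gamma)_v$. So \eqref{recip} gives $(U/U')=(U'/U)(-1/U)$ and $(\gamma/U)(\gamma/U')^{-1}=(U/\gamma)(U'/\gamma)^{-1}$, and the lemma follows.
\end{proof}

Suppose that $2,q\in S$. For $\beta\in R[1/S]$ with $U(\beta)\neq0$, write $\{\beta\}:=(V(\beta)/U(\beta))_{L_0}$, the symbol being taken relative to $S$.

\begin{lemma}\label{mult}
Let $\alpha\in G$ be prime to every $\ell\in S$, and let $\beta\in R[1/S]$ with $U(\beta)\neq0$. Suppose that $U(\alpha)$ and $U(\alpha\beta)/U(\beta)$ are non-zero fourth powers at every place above $S$. Then
\[
\{\alpha\beta\}=[\alpha]\{\beta\}\rs{\alpha}{\tau(\beta)}_L.
\]
\end{lemma}
\begin{proof}
Both sides vanish unless $\alpha\beta$ is coprime to $\tau(\alpha\beta)$, so assume that it is. If $V(\alpha)=0$, then $\alpha$ is a rational integer, hence $\alpha=1$. Otherwise apply Lemma~\ref{kubota} to the pairs attached to $\alpha\beta$ and $\beta$, for which $\gamma=-V(\alpha)\beta\tau(\beta)$. If $\pp\mid V(\alpha)$, then $\lambda_\pp\equiv U(\alpha)$. So the factor $V(\alpha)$ contributes $(U(\alpha)/V(\alpha))_{L_0}$, which equals $[\alpha]$ by \eqref{recip}. A prime $\pp\mid\beta\tau(\beta)$ splits in $L$, and exactly one prime $\mathfrak P$ above it divides $\tau(\beta)$. Since $\mathfrak P\nmid\beta$, we have $\lambda_\pp\equiv\alpha\bmod\mathfrak P$. So the factor $\beta\tau(\beta)$ contributes $(\alpha/\tau(\beta))_L$.
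\end{proof}

Integers congruent to $1$ modulo $16q$ are fourth powers at the places above $2q$. Taking $S=\{2,q\}$ therefore gives the first identity in \eqref{twisted}. The second follows from \eqref{recip} and $\tau(i)=i$.

\subsection{The sieve}
We will prove two estimates for the sequences \eqref{defan}.

\begin{prop}\label{typeI}
For every admissible pair, every $j$ and $F'$, and every $\epsilon>0$, we have
\[
\sum_{\Norm\nn\leq X,\ \dd\mid\nn}a_\nn\ll X^{1-\frac1{8000}+\epsilon}
\]
uniformly in $X\geq2$ and in the non-zero ideal $\dd$ of $\OO_M$.
\end{prop}

\begin{prop}\label{typeII}
For every admissible pair there is a choice of $F'$ such that, for every $j$ and every $\epsilon>0$,
\[
\sum_{\Norm\mm\leq X_1}\sum_{\Norm\nn\leq X_2}v_\mm v'_\nn a_{\mm\nn}\ll(X_1+X_2)^{\frac1{24}}(X_1X_2)^{1-\frac1{24}+\epsilon}
\]
uniformly in $X_1,X_2\geq2$ and in complex numbers $v_\mm,v'_\nn$ of modulus at most $1$.
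\end{prop}

By \cite[Proposition 5.2]{FIMR}, if a bounded sequence indexed by the ideals of a number field satisfies these two estimates with exponents $\theta_1$ and $\theta_2$ in place of $\frac1{8000}$ and $\frac1{24}$, then
\[
\sum_{\Norm\nn\leq X}a_\nn\Lambda(\nn)\ll X^{1-\frac{\theta_1\theta_2}{2+\theta_2}+\epsilon}.
\]
Here $\theta_1\theta_2/(2+\theta_2)=1/392000$. After partial summation, and after discarding prime powers and primes of degree greater than one, we obtain
\[
\sum_{\substack{\pp\in\CC\cap\PP\\ \Norm\pp\leq X}}[\bb\pp]^j\ll X^{1-\frac1{400000}}\qquad(j=1,2,3)
\]
for each class $\CC$ in Proposition~\ref{crit}. With $t=\zeta[\bb\pp]$, the indicator functions of $16\mid h(-qp)$ and $32\mid h(-qp)$ are $\frac12(1+t^2)$ and $\frac14(1+t+t^2+t^3)$. Summing over the classes counts each $p$ twice, and Theorem~\ref{mainThm} follows. The rest of the paper proves the three propositions.

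\section{Proof of Proposition~\ref{crit}}

\subsection{A product formula}
For a number field $k$ and $a\in k^\times$, let $\chi_a$ be the idele class character of $k(\sqrt a)/k$. If $i\in k$, let $\langle a\rangle$ be the idele class character $z\mapsto\prod_v(a,z_v)_v$, so that $\langle a\rangle^2=\chi_a$. By the projection formula, the restriction of $\chi_a$ to the ideles of a subfield $k_1$ is $\chi_{\Norm_{k/k_1}a}$. The same holds for $\langle a\rangle$ if $i\in k_1$. We write $(\cdot,\cdot)_{v,2}$ for quadratic Hilbert symbols.

Let $\theta$ be the restriction of $\langle\kappa\rangle$ from $\Q(i)$ to $\Q$. It is trivial at infinity, and $\theta^2=\chi_q$. If $q=2$, it is unramified at all odd primes, so it cuts out $\Q(\sqrt{2+\sqrt2})$. If $q$ is odd, then $(\kappa/m)=(m/\kappa)$ for odd integers $m$ by biquadratic reciprocity and $(-1/\kappa)=1$, so $\theta$ is a quartic Dirichlet character modulo $q$. In both cases $\theta=\theta_0^2$ for some Dirichlet character $\theta_0$. Here we use $q\not\equiv5\bmod8$.

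Let $p\equiv3\bmod4$ with $8\mid h(-qp)$. Put $E:=\Q(\sqrt{-qp})$ and $E':=E(i)$, and let $\iota$ be the non-trivial automorphism of $E$. Fix a non-zero $\Delta\in E$ of trace zero, and for $s\in E\otimes\Q_v$ put $I(s):=(s-\iota s)/(2\Delta)\in\Q_v$. The prime $\kappa$ ramifies in $E'/\Q(i)$; let $\mathfrak K$ be the prime above it.

\begin{lemma}\label{product}
Suppose that $\Xi\in E'^\times$ satisfies
\[
\Norm_{E'/\Q(i)}\Xi=\kappa B_0^2,\qquad(\Xi)=\mathfrak K\mathfrak U^2
\]
for some $B_0\in\Q(i)$ and some fractional ideal $\mathfrak U$. Put $\uu:=\Norm_{E'/E}\mathfrak U$ and $n:=\Norm\uu=B_0\overline{B_0}$, and let $\Omega$ be the restriction of $\langle\Xi\rangle$ to the ideles of $E$. Then there is an idele $s=(s_v)$ of $E$, indexed by the places $v$ of $\Q$, that generates $\iota\uu$ and satisfies $\Norm s_v=n$ and $I(s_v)\neq0$ for all $v$. For every such $s$,
\begin{equation}\label{tdef}
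t:=\prod_v\Omega_v(s_v)\,(n,I(s_v))_{v,2}
\end{equation}
equals $1$ if $32\mid h(-qp)$, equals $-1$ if $16$ exactly divides $h(-qp)$, and equals $\pm i$ otherwise.
\end{lemma}
\begin{proof}
Put $\eta:=\Norm_{E'/E}\Xi$. The projection formula gives
\begin{equation}\label{omega}
\Omega^2=\chi_\eta,\qquad\Omega|_\Q=\theta\chi_n.
\end{equation}
Also $(\eta)=\qq\uu^2$, where $\qq$ is the prime of $E$ above $q$. By genus theory the class of $\qq$ has order $2$. So the classes of $\uu$ and $\iota\uu$ have order $4$.

\textit{Step 1: the character $\psi_4:=\chi_\eta\cdot(\theta\circ\Norm)^{-1}$ of $E$ is unramified.} This is clear away from $2q$. If $q$ is odd, then on the units at $\qq$ both $\chi_\eta$ and $\theta\circ\Norm$ are the Legendre symbol of the residue field, so $\psi_4$ is unramified at $\qq$.

It remains to work at $2$. Suppose that $\Xi_0\in E'\otimes\Q_2$ has norm $\kappa$ down to $\Q_2(i)$, and let $\eta_0$ be its norm down to $E\otimes\Q_2$. By Hilbert's Theorem 90, $\Xi/\Xi_0$ is a square times an element of $\Q_2(i)^\times$. Hence $\eta/\eta_0$ is a square times some $r\in\{1,5,2,10\}$.

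If $q$ is odd, then $E$ is unramified at $2$, so we can take $\Xi_0\equiv1\bmod4$. As $\eta$ has even valuations above $2$, we get $r\in\{1,5\}$. Thus $\chi_\eta$ is unramified at $2$, and so is $\theta$. If $q=2$, then $p\equiv7\bmod8$, so $E\otimes\Q_2=\Q_2(\sqrt2)$ and $E'\otimes\Q_2=\Q_2(\zeta_8)$. Take $\Xi_0=1+\zeta_8^3$, where $\zeta_8^2=i$. Then $\eta_0=2\pm\sqrt2$, so $\chi_{\eta_0}=\theta\circ\Norm$ on $\Q_2(\sqrt2)^\times$, while $\chi_r$ is unramified there. This completes Step 1.

\textit{Step 2: a character of order $8$.} Since $\psi_4^2=\chi_q\circ\Norm\neq1$, we see that $\psi_4$ is a class group character of order $4$. The $2$-part of the class group is cyclic of order $2^m\geq8$, so $\psi_4=\psi^2$ for a class group character $\psi$ of order $8$. As $\iota\uu$ has order $4$, the value $\psi(\iota\uu)$ has order $4$, $2$, or $1$ according as $m=3$, $m=4$, or $m\geq5$. We will show that $t=\psi(\iota\uu)$.

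By \eqref{omega}, the character $\psi\Omega^{-1}(\theta_0\circ\Norm)$ has trivial square. Hence
\begin{equation}\label{psi}
\psi=\Omega\cdot\chi_\xi\cdot(\theta_0\circ\Norm)^{-1}
\end{equation}
for some $\xi\in E^\times$. After multiplying $\xi$ by a square we may assume that $I(\xi)\neq0$. Since $\psi$ is trivial on the ideles of $\Q$, restricting \eqref{psi} to them gives $\chi_{\Norm\xi}=\chi_n$. Thus $\Norm\xi\in n\Q^{\times2}$, and $n$ is a norm from $E$. A local unit that is a norm is the norm of a unit, so some idele generating $\iota\uu$ has norm $n$. Multiplying its components by units of norm one, we can arrange that $I(s_v)\neq0$.

\textit{Step 3: eliminating $\xi$.} For any $s$ as in the statement, $\Norm s=n$ is a principal idele. So \eqref{psi} gives $\psi(\iota\uu)=\Omega(s)\chi_\xi(s)$. By Hilbert's Theorem 90, $s_v=rZ^2\xi$ with $r\in\Q_v^\times$ and $Z\in(E\otimes\Q_v)^\times$. Using $\chi_{\xi,v}(-\xi)=1$ and the projection formula, we find that
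\[
\chi_{\xi,v}(s_v)=\chi_{\xi,v}(-r)=(n,-r)_{v,2}.
\]
Write $\xi=\xi_0+\xi_1\Delta$ and $Z=z_0+z_1\Delta$. Then
\[
I(\xi)I(\xi Z^2)=(\xi_1z_0+\xi_0z_1)^2-\Norm(\xi)z_1^2
\]
is a norm from $\Q_v(\sqrt n)$. It follows that $\chi_{\xi,v}(s_v)=(n,-I(\xi)I(s_v))_{v,2}$. Finally, the product of $(n,-I(\xi))_{v,2}$ over all $v$ is $1$.
\end{proof}

As a check, take $q=2$ and $\Xi=(A+\sqrt{-2p})/(1+i)$. For
\[
(p,A,n)=(31,\,1+9i,\,9),\quad(127,\,-1+7i,\,73),\quad(223,\,-7+9i,\,153),
\]
the product \eqref{tdef} is $-i$, $-1$, and $1$. The class numbers are $8$, $16$, and $32$.

\subsection{Generic generators}
For $\alpha$ as in \eqref{coords}, write $\alpha\sigma(\alpha)=A+B\sqrt\kappa$ with $A,B\in\Q(i)$. Then
\begin{equation}\label{AB}
\begin{gathered}
A=x+f,\qquad x:=w_0^2-qw_1^2,\qquad f:=\kappa\omega^2-\ok\,\oo^2,\\
B=U\sigma(V)+V\sigma(U)=2(w_0\omega-\ok w_1\oo),\qquad\Norm\alpha=A^2-\kappa B^2.
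\end{gathered}
\end{equation}
Note that $A+\overline A=2x$.

\begin{lemma}\label{exist}
There is a finite set of integral ideals of $M$ such that, for every $\pp\in\PP$ of norm $p$, there is an $\aaa$ in this set for which $\aaa\pp$ has a generator with norm in $-qp\,\Q^{\times2}$.
\end{lemma}
\begin{proof}
We first check that the quadratic Hilbert symbols of $\kappa$ and $-qp$ over $\Q(i)$ are trivial. The element $\kappa$ is a square modulo $p$, because its norm $q$ is. Suppose that $q$ is odd and $\kappa=a+bi$. Then $2a$ is a square modulo $q$, since $(q/|a|)_2=1$. Hence $\kappa$ is a square modulo $\ok$, and $\ok p$ is a square modulo $\kappa$. As $-qp=-\kappa\cdot\ok p$, the symbols at $\kappa$ and $\ok$ are trivial. In all cases the only remaining place is $1+i$, which is covered by the product formula.

So there is an element $P=A_1+B_1\sqrt\kappa$, with $A_1,B_1\in\Q(i)$, such that $P\tau(P)=-qp$. The solutions are dense in the complex points of this conic, so we may assume that $\re A_1\neq0$. Then $\varpi:=P+\overline P\in M$ satisfies
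\[
\varpi\sigma(\varpi)=P^2+2\overline{A_1}P+P\tau(P)=4\re(A_1)P.
\]
Hence $\Norm\varpi\in-qp\,\Q^{\times2}$, and $(\varpi)\pp^{-1}$ has norm in $q\Q^{\times2}$. In each narrow ideal class that contains an ideal with norm in $q\Q^{\times2}$, fix an integral ideal $\aaa$ with this property. Multiplying $\varpi$ by a suitable totally positive element, whose norm is then a square, gives a generator of $\aaa\pp$.
\end{proof}

Put $y:=w_0+w_1\sqrt q$ and $z:=\omega\sqrt\kappa+\oo\sqrt{\ok}$. Regard
\[
\alpha,\quad U,\quad V,\quad\omega,\quad w_1,\quad y,\quad z,\quad B
\]
as forms in the four rational coordinates of $\alpha$, with coefficients in $L$. They are absolutely irreducible. Let $\mathcal F$ consist of these forms and their Galois conjugates, keeping one form from each proportionality class. The locus $\mathcal Z\subset\mathbb A^4$ where at least two members of $\mathcal F$ vanish is defined over $\Q$ and has codimension $2$. So it has $O(\ell^2)$ points modulo a large prime $\ell$.

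For the rest of this section we fix a finite set of primes $S$ with the following properties. It contains the prime divisors of $F_1$ and of the norms of the ideals in Lemma~\ref{exist}. The constants of proportionality just mentioned and $\sqrt\kappa+\sqrt{\ok}$ are $S$-units. Finally, $\#\mathcal Z(\mathbb F_\ell)<((\ell-1)/8)^3$ for all $\ell\notin S$.

We call $\alpha\in\OO_M$ \textit{generic} if the members of $\mathcal F$ take non-zero and pairwise coprime values in $\OO_L[1/S]$ at $\alpha$. We call a non-zero $\mu\in\OO_M$ \textit{simple} if, above each $\ell\notin S$, it has at most one prime divisor, and that prime has degree one. Generic elements are simple, because their conjugates are pairwise coprime.

\begin{lemma}\label{generic}
Let $\mu$ be simple, and let $m$ be a positive integer with all prime factors in $S$. Then every residue class of $\OO_M$ modulo $m$ contains a $\beta$ such that $\mu\beta^8$ is generic.
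\end{lemma}
\begin{proof}
Let $\mathcal Z'$ be the preimage of $\mathcal Z$ under $\beta\mapsto\mu\beta^8$. This map is finite over $\Q$, so $\mathcal Z'$ has codimension $2$. For $\ell\notin S$, the element $\mu\beta^8$ takes at least $((\ell-1)/8)^3$ values modulo $\ell$, so some $\beta$ avoids $\mathcal Z'$ modulo $\ell$. Ekedahl's sieve \cite{Ekedahl} (see also \cite[Theorem 3.3]{Bhargava}) states that the integer points which reduce into a fixed subscheme of codimension $2$ modulo some prime greater than $T$ have upper density tending to $0$ as $T\to\infty$. Hence a positive proportion of the $\beta$ in the given class avoid $\mathcal Z'$ modulo all $\ell\notin S$. Those for which a member of $\mathcal F$ vanishes at $\mu\beta^8$ have density zero.
\end{proof}

Let $\pp\in\PP$ have norm $p\notin S$. We say that $\alpha\in\OO_M$ is \textit{adapted} to $\pp$ if $\Norm\alpha\in-qp\,\Q^{\times2}$ and $\alpha\OO_M[1/S]$ is $\pp$ times the eighth power of an integral ideal. By Lemmas~\ref{exist} and~\ref{generic}, each such $\pp$ has a generic adapted element.

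Let $\alpha$ be generic and adapted to $\pp$, and take $\Delta\in E$ with $\Delta^2=\Norm\alpha$. By \eqref{AB}, the norm of $A+\Delta$ down to $\Q(i)$ is $\kappa B^2$. So its valuations at two primes of $E'$ that are conjugate over $\Q(i)$ have the same parity. At an inert prime we can correct the parity by an element of $\Q(i)$, and among the ramified primes the valuation is odd only at $\mathfrak K$. Outside $S$ all valuations are even: $B$ is coprime to $\Norm\alpha$, hence to $A$, so $A+\Delta$ and $A-\Delta$ are coprime. There is therefore an $S$-unit $\nu\in\Q(i)$, depending only on the valuations of $A+\Delta$ above $S$, such that
\[
\Xi:=(A+\Delta)/\nu
\]
satisfies the hypotheses of Lemma~\ref{product} with $B_0=B/\nu$. Let $t(\alpha)$ be the resulting product \eqref{tdef}.

\subsection{Evaluating the product}
\begin{lemma}\label{evaluate}
Let $\varpi$ be generic and adapted to a member of $\PP$. Then there is a neighbourhood of $\varpi$ in $\prod_{\ell\in S}M\otimes\Q_\ell$ such that $t(\alpha)\{\alpha\}$ takes the same value in $\{\pm1,\pm i\}$ for all generic $\alpha$ in this neighbourhood that are adapted to a member of $\PP$.
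\end{lemma}
\begin{proof}
We write $\approx$ between two functions of such $\alpha$ if their ratio is constant on some neighbourhood of $\varpi$. Residue symbols are taken relative to $S$, and over $\Q(i)$ if no field is shown. Hilbert symbols are locally constant. So \eqref{recip} shows that $(a/b)_k\approx(b/a)_k$ whenever $a$ and $b$ are coprime products of our forms and of fixed $S$-units. In particular, $(u/b)_k\approx1$ for a fixed $S$-unit $u$.

\textit{The places in $S$ and infinity.} The factor at infinity in \eqref{tdef} is $1$, since $n>0$. Let $v\in S$, and mark the objects attached to $\varpi$ by a star. For $\alpha$ close to $\varpi$ we have $\Norm\alpha=r^2\Norm\varpi$ with $r\in\Q_v$ close to $1$. Identify $E\otimes\Q_v$ with $E^*\otimes\Q_v$ by $\Delta\mapsto r\Delta^*$. Then $A+\Delta$ is close to the invertible element $A^*+\Delta^*$. Hence $\nu=\nu^*$, $\Omega_v=\Omega_v^*$, the ideals $\uu$ and $\uu^*$ agree at $v$, and $n=r'^2n^*$ with $r'\in\Q_v$ close to $1$. Choosing $s_v=r's_v^*$, we see that the factor at $v$ is the same for $\alpha$ as for $\varpi$.

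\textit{The primes $\ell\notin S$ not dividing $n$.} Here $\Xi$ and $s_\ell$ are units, so $\Omega_\ell(s_\ell)=1$. Write $s_\ell=s'+s''\sqrt{-qp}$ with $s',s''\in\Z_\ell$. If $\ell\mid ps''$, then $n$ is a square modulo $\ell$. Otherwise $I(s_\ell)=s''\sqrt{-qp}/\Delta$ has even valuation, because $\alpha$ is adapted. In both cases the factor at $\ell$ is $1$.

\textit{The primes $\ell\notin S$ dividing $n$.} Since $B$ and $\overline B$ are coprime, $\ell=\lp\overline\lp$ in $\Z[i]$, where $\lp\mid B$ and $\overline\lp\nmid B$. Put $e:=v_\lp(B)=v_\ell(n)$. As $\Norm\alpha\equiv A^2\not\equiv0\bmod\lp$, there is a $d\in\Z_\ell^\times$ with $d^2=\Norm\alpha$ and $d\equiv A\bmod\lp$. Then also $d\equiv\overline A\bmod\overline\lp$. Identify $E\otimes\Q_\ell$ with $\Q_\ell^2$ by $\Delta\mapsto(d,-d)$.

The first component of $\Xi$ is congruent to $2A/\nu$ modulo $\lp$ and to $2x/\nu$ modulo $\overline\lp$. Both are units, by genericity. So $\uu$ has valuations $(0,e)$, and we may take $s_\ell=(n,1)$. Then $I(s_\ell)=(n-1)/(2d)$, and the factor at $\ell$ is
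\[
\rs{2A\nu^{-1}}{\lp}^e\rs{2x\nu^{-1}}{\overline\lp}^e\rs{-2A}{\lp}^{2e}.
\]
Multiplying over all places gives
\begin{equation}\label{tAB}
t(\alpha)\approx\rs{A}{B}^{-1}\rs{x}{\overline B}.
\end{equation}

\textit{The second symbol in \eqref{tAB}.} Put $g:=\sqrt\kappa\,z=\kappa\omega+\sqrt q\,\oo\in K(i)$ and $g_0:=(\sqrt\kappa+\sqrt{\ok})z\in K$. Their ratio is a fixed $S$-unit. The norms of $y$ and $g$ from $K(i)$ to $\Q(i)$ are $x$ and $\kappa f$, and
\[
\overline B\equiv-2w_1g\bmod y,\qquad B\equiv2\omega y\bmod g.
\]
By \eqref{normrule} and \eqref{lower},
\[
\rs{x}{\overline B}\approx\rs{\overline B}{x}=\rs{\overline B}{y}_{K(i)}\approx\rs{w_1g_0}{y}_{K(i)}=1.
\]

\textit{The first symbol in \eqref{tAB}.} We have $V\sigma(V)=\omega^2-\ok w_1^2$, and \eqref{AB} gives
\[
\omega^2A-fV\sigma(V)=\tfrac12B(w_0\omega+\ok w_1\oo).
\]
Hence $(A/B)=(f/B)(V\sigma(V)/B)(\omega/B)^{-2}$. Since $(y/g)_{K(i)}=(y/g_0)_{K(i)}=1$ by \eqref{lower}, we have
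\[
\rs{f}{B}\approx\rs{B}{g}_{K(i)}\approx\rs{\omega}{g}_{K(i)}=\rs{\omega}{f}\approx\rs{f}{\omega}\approx\rs{\oo}{\omega}^2.
\]
Since $\sigma(V)=2\omega-V$, we have $B\equiv2\omega U\bmod V$, and so
\[
\rs{V\sigma(V)}{B}\approx\rs{B}{V}_{L_0}\approx\rs{U}{V}_{L_0}\rs{\omega}{V\sigma(V)}\approx\{\alpha\}\rs{w_1}{\omega}^2.
\]
Finally, $(\omega/B)\approx(B/\omega)\approx(w_1\oo/\omega)$. Together these give $(A/B)\approx\{\alpha\}$, and the lemma follows from \eqref{tAB}.
\end{proof}

\subsection{Conclusion}
Choose a multiple $F_2$ of $F_1$ whose set of prime factors is $S$, and which is so divisible that every element congruent to $1$ modulo $F_2$ in $\prod_{\ell\in S}\OO_M\otimes\Z_\ell$ is the eighth power of an element congruent to $1$ modulo $F_1$. By \eqref{eight}, if a narrow ray class modulo $F_2$ meets $\PP$, then all its degree one primes lie in $\PP$.

Fix such a class, a prime $\pp_0\in\PP$ in it, and a generic $\varpi$ adapted to $\pp_0$. Choose $r\geq1$ such that $\pp_0^r=(\pi_0)$ with $\pi_0\equiv1\bmod F_2$, and put $\bb:=\pp_0^{8r-1}$. Let $\pp\in\PP$ lie in the same class, with $p=\Norm\pp$ not dividing $\Norm\varpi$. Then $\pp=\gamma\pp_0$ for a totally positive $\gamma\equiv1\bmod^\times F_2$. The element $\alpha:=\gamma\pi_0^8$ generates $\bb\pp$ and is congruent to $1$ modulo $F_2$. Moreover, $\varpi\alpha$ is simple and adapted to $\pp$.

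By Lemma~\ref{generic} and the choice of $F_2$, there is a $\beta\equiv1\bmod F_1$ such that $\varpi\alpha\beta^8$ is generic and $\alpha\beta^8$ is as close to $1$ at $S$ as we please. The element $\varpi\alpha\beta^8$ is again adapted to $\pp$. Lemmas~\ref{evaluate} and~\ref{mult} give
\[
t(\varpi\alpha\beta^8)^{-1}=\zeta_1\{\varpi\alpha\beta^8\}=\zeta_1\{\varpi\}[\alpha\beta^8]\rs{\alpha\beta^8}{\tau(\varpi)}_L,
\]
where $\zeta_1\in\{\pm1,\pm i\}$ depends only on $\varpi$. In particular, no factor on the right vanishes. By \eqref{twisted},
\[
[\alpha\beta^8]=[\alpha][\beta]^8\rs{\beta}{\tau(\beta)}_L^{28}\rs{\alpha}{\tau(\beta)}_L^8=[\alpha]=[\bb\pp].
\]
The remaining symbol equals $(\alpha/\tau(\varpi))_L$, which depends only on $\alpha$ modulo $\Norm\varpi$.

Now split our class into narrow ray classes $\CC$ modulo $F:=F_2\,|\Norm\varpi|\,\Norm\bb$. Each pair $(\bb,\CC)$ is admissible. For the primes $\pp$ in one class $\CC$ we can choose the elements $\gamma$ so that all the $\alpha$ are congruent modulo $F$. Then $t(\varpi\alpha\beta^8)^{-1}=\zeta[\bb\pp]$ with $\zeta$ depending only on $\CC$. Proposition~\ref{crit} now follows from Lemma~\ref{product}.

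\section{Proof of Proposition~\ref{typeI}}
We identify $R$ with $\Z^4$ by the coordinates $(w_0,w_1,\re\omega,\im\omega)$ and use the Euclidean norm. In this section $S=\{2,q\}$. The main estimate is the following.

\begin{lemma}\label{boxes}
Let $H\geq2$ and $j\in\{1,2,3\}$, and let $C\subset\mathbb R^4$ be a convex subset of the ball $|\alpha|\leq H$. Let $\Phi:R\to\mathbb C$ be supported on $G$, bounded by $1$, and periodic modulo $mR$ for some positive integer $m\leq H^{1/400}$. Then
\[
\Sigma:=\sum_{\alpha\in R\cap C}\Phi(\alpha)[\alpha]^j\ll H^{4-\frac1{400}+\epsilon}.
\]
\end{lemma}

We first deduce Proposition~\ref{typeI}. Fix an integral $\nn_0\in\CC$ and a generator $\alpha_0\equiv1\bmod F_1$ of $\bb\nn_0$. The ideals $\bb\nn$ with $\nn\in\CC$ integral are those generated by an $\alpha\equiv\alpha_0\bmod F\bb$ with the same signs as $\alpha_0$. Such a generator is unique up to totally positive units congruent to $1$ modulo $F$. By \cite[Chapter VI, \S3]{Lang}, we can select one generator for each $\nn$ with $\Norm\nn\leq X$ by requiring that $\alpha\in H\mathcal D$. Here $H\asymp X^{1/4}$, and $\mathcal D$ is a fixed subset of the unit ball with Lipschitz parametrizable boundary.

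If $\Norm\dd>H^{1/500}$, the trivial bound $O(X/\Norm\dd)$ suffices. Otherwise all congruence conditions on $\alpha$, including those coming from $\dd$ and $F'$, have a common period $m\ll H^{1/500}$. Tile $\mathbb R^4$ by cubes of side $H^{1-1/2000}$. The cubes meeting the boundary of $H\mathcal D$ contain $O(H^{4-1/2000})$ lattice points. To each of the $O(H^{4/2000})$ cubes inside $H\mathcal D$ we apply Lemma~\ref{boxes}. The total is $O(H^{4-1/2000+\epsilon})$, as required.

It remains to prove Lemma~\ref{boxes}. We may assume that $H$ is large, and we put
\[
W:=H^{1/400},\qquad Y:=H^{2/3}W.
\]
By a \textit{plane} we mean a subgroup $\Lambda\subset R$ of rank two, and $\det\Lambda$ is its covolume in its real span. We use two elementary bounds. A plane has $O(\rho+\rho^2/\det\Lambda)$ non-zero points of length at most $\rho$, and $O(1+\rho^2/\det\Lambda)$ of these are primitive in $\Lambda$.

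\subsection{Counting planes}
For a plane with basis $\alpha,\alpha'$ put $\gamma(\Lambda):=U(\alpha)V(\alpha')-U(\alpha')V(\alpha)\in\OO_{L_0}$. This is defined up to sign. The Pl\"ucker coordinates of $\Lambda$ are
\[
P_0=w_0\omega'-w_0'\omega,\quad P_1=w_1\omega'-w_1'\omega,\quad a=w_0w_1'-w_0'w_1,\quad b=\im(\oo\omega').
\]
They satisfy $\im(\overline{P_0}P_1)=ab$, and
\[
\gamma(\Lambda)=\gamma_0+(a+2bi)\sqrt{\ok},\qquad\gamma_0:=P_0-\ok\overline{P_1}.
\]
So $\gamma(\Lambda)$ determines $a$, $b$, and $\gamma_0$, and then
\begin{equation}\label{pluecker}
\im(\kappa P_1^2+\overline{\gamma_0}P_1)=ab.
\end{equation}
The binary form $\im(\kappa P_1^2)$ has the non-square discriminant $4q$. In particular, $\gamma(\Lambda)=0$ would force all Pl\"ucker coordinates to vanish, so $\gamma(\Lambda)\neq0$.

Factor $|\Norm\gamma(\Lambda)|=gQ$, where $Q$ is the product of the primes $\ell\nmid2q$ that divide this norm exactly once. Then $g$ is a squarefull number times a divisor of $2q$.

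Let $D\geq1$, and consider planes with $\det\Lambda\leq D$. Their Pl\"ucker coordinates and the conjugates of $\gamma(\Lambda)$ are $O(D)$. By the divisor bound, there are $O(D^\epsilon)$ choices of $\gamma(\Lambda)$ with a given norm. For each of them, completing the square shows that \eqref{pluecker} has $O(D^\epsilon)$ solutions $P_1\ll D$. A Pl\"ucker vector with greatest common divisor $e$ comes from $O(e^{1+\epsilon})$ planes, namely the subgroups of index $e$ in a saturated plane, and $e^4\mid g$. Hence a given value $gQ\ll D^4$ occurs for $O(D^\epsilon g^{1/4})$ planes. Since $\sum_{g>Z}g^{-3/4}\ll Z^{-1/4}$ over the possible values of $g$, we obtain
\begin{equation}\label{countall}
\#\{\Lambda:\det\Lambda\leq D\}\ll D^{4+\epsilon}
\end{equation}
and
\begin{equation}\label{countbad}
\#\{\Lambda:\det\Lambda\leq Y,\text{ and }g>W^8\text{ or }gQ<Y^4W^{-8}\}\ll Y^{4+\epsilon}W^{-2}.
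\end{equation}
We call a plane \textit{good} if $Y/W\leq\det\Lambda\leq Y$, $g\leq W^8$, and $gQ\geq Y^4W^{-8}$.

\subsection{Covering by planes}
If $[\alpha]\neq0$, then $\alpha$ is primitive in $R$. For a primitive $\alpha$ with $|\alpha|\leq H$, the lattice $\alpha\wedge R\cong R/\Z\alpha$ has rank $3$ and covolume $|\alpha|^2$. Its pairs of opposite non-zero vectors correspond to the planes containing $\alpha$, with length corresponding to determinant. Let $\mu(\alpha)\ll H^{2/3}$ be the length of its shortest non-zero vector. Counting lattice points in a ball, we see that the number of planes containing $\alpha$ with $\det\Lambda\leq Y$ is
\[
\frac{2\pi Y^3}{3|\alpha|^2}+O\left(\frac{Y^2}{\mu(\alpha)^2}\right).
\]
Grouping the $\alpha$ according to a plane attaining $\mu(\alpha)$ and using \eqref{countall}, we find that
\[
\sum_\alpha\frac1{\mu(\alpha)^2}\ll\sum_{\det\Lambda\ll H^{2/3}}\frac{H^2}{(\det\Lambda)^3}\ll H^{\frac83+\epsilon}.
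\]
Therefore
\begin{equation}\label{cover}
\Sigma=\frac3{2\pi Y^3}\sum_{\det\Lambda\leq Y}\ \sum_{\alpha\in\Lambda\cap C}|\alpha|^2\Phi(\alpha)[\alpha]^j+O\left(H^{4+\epsilon}W^{-1}\right).
\end{equation}
Each inner sum is $O(H^4/\det\Lambda)$. By \eqref{countall} and \eqref{countbad}, the planes that are not good contribute $O(H^{4+\epsilon}W^{-1})$. We will show that, for every good plane and every convex $C$ in our ball,
\begin{equation}\label{planebound}
\sum_{\alpha\in\Lambda\cap C}\Phi(\alpha)[\alpha]^j\ll H^{\frac43+\epsilon}W^{-2}=\frac{H^{2+\epsilon}}{YW}.
\end{equation}
The intersection of $C$ with a ball is convex, so partial summation inserts the weight $|\alpha|^2$ at the cost of a factor $H^2$. Lemma~\ref{boxes} then follows from \eqref{countall}, \eqref{cover}, and \eqref{planebound}.

\subsection{The spin on a plane}
Fix a good plane $\Lambda$, and write $\gamma=\gamma(\Lambda)$. We may assume that there is an $\alpha_0\in\Lambda\cap G$ with $[\alpha_0]\neq0$. For each prime $\pp\mid\gamma$ of $L_0$ not dividing $2q$, there is an additive map $\lambda_\pp:\Lambda\to\OO_{L_0}/\pp$ such that
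\[
(U(\alpha),V(\alpha))\equiv\lambda_\pp(\alpha)\,(U(\alpha_0),V(\alpha_0))\bmod\pp.
\]
Put $\chi(\alpha):=\prod_\pp(\lambda_\pp(\alpha)/\pp)^{v_\pp(\gamma)}$, the product being over these primes. We claim that
\begin{equation}\label{onplane}
[\alpha]=[\alpha_0]\chi(\alpha)\qquad\text{for all $\alpha\in\Lambda\cap G$ that are primitive in $\Lambda$.}
\end{equation}
If a prime $\pp$ divides $U(\alpha)$ and $V(\alpha)$, then $\pp\nmid2q$. Also $\pp\mid\gamma$, because $\alpha$ belongs to a basis of $\Lambda$. So both sides vanish. Otherwise complete $\alpha_0$ to a basis $\alpha_0,\alpha_1$, and write $\alpha=n_0\alpha_0+n_1\alpha_1$ with $n_0$ and $n_1$ coprime. If $n_1=0$, then $\alpha=\alpha_0$. If $n_1\neq0$, apply Lemma~\ref{kubota} to the pairs attached to $\alpha$ and $\alpha_0$, whose determinant is $\pm n_1\gamma$. It gives $[\alpha]=[\alpha_0]\chi(\alpha)(n_0/n_1)_{L_0}$. The last symbol is $1$ by \eqref{normrule} and \eqref{lower}, which proves \eqref{onplane}.

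By M\"obius inversion, the sum in \eqref{planebound} is at most $\sum_{d\geq1}|\Sigma_d|$ in absolute value, where
\[
\Sigma_d:=\sum_{\alpha\in d\Lambda\cap C}\Phi(\alpha)\chi(\alpha)^j.
\]
Put $P:=H^{4/3}$. Since $\det\Lambda\geq H^{2/3}$, we have $\Sigma_d\ll H/d+P/d^2$, and $\Sigma_d=0$ for $d>H$. So the terms with $d>W^2$ contribute $O(PW^{-2})$. It suffices to prove that
\begin{equation}\label{goal}
\Sigma_d\ll H^\epsilon PW^{-4}\qquad\text{for }d\leq W^2.
\end{equation}

Above each $\ell\mid Q$ there is exactly one prime $\pp$ dividing $\gamma$. It has degree one, and $v_\pp(\gamma)=1$. The corresponding maps $\lambda_\pp$ combine to an additive map $\lambda:\Lambda\to\Z/Q\Z$. Thus $\chi(\alpha)$ is the product of $\varphi(\lambda(\alpha))$ and a function that is periodic modulo $g\Lambda$, where $\varphi$ is a Dirichlet character modulo $Q$ whose components all have order $4$. We need the following spacing property:
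\begin{equation}\label{spacing}
Q'\mid Q,\quad 0\neq\beta\in\Lambda,\quad\lambda(\beta)\equiv0\bmod Q'\quad\Longrightarrow\quad|\beta|\gg Q'^{1/2}.
\end{equation}
Indeed, for each prime $\ell\mid Q'$, the elements $\beta$ and $\tau(\beta)$ have a common prime factor above $\ell$. By Lemma~\ref{degone} this is impossible if $\ell$ divides $\Norm\beta$ only once. Hence $Q'^2\mid\Norm\beta$, and $\Norm\beta\ll|\beta|^4$.

\subsection{Amplification}
Let $\beta_0$ be a shortest non-zero vector of $\Lambda$, so that $|\beta_0|^2\ll\det\Lambda\leq Y$. Put
\[
e:=mdg\leq W^{11},\qquad Q_1:=Q/\gcd(Q,e\lambda(\beta_0)).
\]
By \eqref{spacing}, $\gcd(Q,\lambda(\beta_0))\ll Y$. As $Y^4W^{-16}\leq Q\ll Y^4$, we get
\begin{equation}\label{Q1}
H^2W^{-24}\ll Q_1\ll H^{\frac83}W^4.
\end{equation}
Let $\varphi_1$ be the component of $\varphi^j$ modulo $Q_1$; it is primitive. As a function on $\Lambda$, the summand of $\Sigma_d$ is $\varphi_1(\lambda(\alpha))$ times a function that is bounded by $1$ and invariant under translation by $e\beta_0$.

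Put $J:=H^{1/8}$ and $T:=H^{1/2}$. Let $\mathcal J$ be the set of primes in $(J/2,J]$ that do not divide $Q$, so that $\#\mathcal J\gg J/\log H$. We translate $\alpha$ by $eut\beta_0$ and average over $u\in\mathcal J$ and integers $1\leq t\leq T$. The points of $\Lambda\cap C$ lie on $O(1+H|\beta_0|/\det\Lambda)=O(H^{2/3})$ lines parallel to $\beta_0$, and each line meets $C$ in an interval. So the translation costs
\[
O(eJTH^{2/3})=O(W^{11}H^{31/24})=O(PW^{-4}).
\]
Since $eu\lambda(\beta_0)$ is invertible modulo $Q_1$, we obtain
\begin{equation}\label{amplified}
\Sigma_d\ll\frac{\log H}{JT}\sum_{y\bmod Q_1}r(y)\left|\sum_{t\leq T}\varphi_1(y+t)\right|+PW^{-4}.
\end{equation}
Here $r(y)$ counts the pairs $(\alpha,u)\in(\Lambda\cap C)\times\mathcal J$ with $\lambda(\alpha)\equiv yeu\lambda(\beta_0)\bmod Q_1$. Clearly $\sum_yr(y)\ll PJ$.

The sum $\sum_yr(y)^2$ counts the quadruples $(\alpha,u,\alpha',u')$ for which $\beta:=u'\alpha-u\alpha'$ satisfies $\lambda(\beta)\equiv0\bmod Q_1$. We have $|\beta|\leq2JH$. By \eqref{spacing}, there are $O(1+J^2H^2/Q_1)$ possibilities for $\beta$. Fix one of them. The quadruples with $u=u'$ number $O(PJ)$. If $u\neq u'$ are given, then $\alpha$ is determined modulo $u\Lambda$, which leaves $O(P/J)$ choices, and $\alpha$ determines $\alpha'$. Using \eqref{Q1}, we conclude that
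\[
Q_1^{1/2}\sum_yr(y)^2\ll PJ\left(Q_1^{1/2}+J^2H^2Q_1^{-1/2}\right)\ll PJ\left(H^{\frac43}W^2+H^{\frac54}W^{12}\right)\ll P^2JW^2.
\]
For a primitive character of squarefree modulus $Q_1$, Burgess's moment estimate \cite{Burgess1, Burgess2} states that
\[
\sum_{y\bmod Q_1}\left|\sum_{t\leq T}\varphi_1(y+t)\right|^6\ll Q_1T^3+Q_1^{\frac12+\epsilon}T^6.
\]
By \eqref{Q1}, the second term dominates. H\"older's inequality now bounds the first term in \eqref{amplified} by
\[
\frac{H^\epsilon}{J}(PJ)^{\frac23}(P^2JW^2)^{\frac16}=H^\epsilon P\left(\frac{W^2}{J}\right)^{\frac16}=H^\epsilon PW^{-8}.
\]
This proves \eqref{goal}, and with it Lemma~\ref{boxes} and Proposition~\ref{typeI}.

\section{Proof of Proposition~\ref{typeII}}
We first separate the variables. Consider two narrow ray classes $\CC_1$ and $\CC_2$ modulo $F$ with $\CC_1\CC_2=\CC$. Choose degree one primes $\bb_1\in\CC_1^{-1}$, $\bb_2\in\CC_2^{-1}$, and $\cc\in\CC$ above three distinct rational primes not dividing $F$. Let $F'$ be the product of $F$ and the norms of all primes chosen for the finitely many pairs $(\CC_1,\CC_2)$. It suffices to bound the sum over $\mm\in\CC_1$ and $\nn\in\CC_2$ coprime to $F'$. Write
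\[
\bb_1\mm=(\alpha),\qquad\bb_2\nn=(\beta),\qquad\cc\bb=(\gamma_1),\qquad\cc\bb_1\bb_2=(\gamma_2),
\]
with all four generators congruent to $1$ modulo $F_1$. After multiplying by units we may assume that $|\alpha|\ll X_1^{1/4}$ and $|\beta|\ll X_2^{1/4}$. Since $\gamma_2\bb\mm\nn=(\alpha\beta\gamma_1)$, formula \eqref{twisted} gives
\[
[\bb\mm\nn][\gamma_2]\rs{\gamma_2}{\tau(\bb\mm\nn)}_L=[\alpha][\beta][\gamma_1]\rs{\gamma_1}{\tau(\alpha\beta)}_L\rs{\alpha}{\tau(\beta)}_L.
\]
The last two factors on the left are non-zero, by Lemma~\ref{degone} and the choice of $F'$. So we are reduced to estimating
\[
\mathcal B:=\sum_\alpha\sum_\beta v_\alpha v'_\beta\rs{\beta}{\tau(\alpha)}_L^j,\qquad|v_\alpha|,|v'_\beta|\leq1,
\]
where distinct $\alpha$, and likewise distinct $\beta$, generate distinct ideals. By the symmetry in \eqref{twisted}, we may assume that $X_1\leq X_2$.

The remaining argument follows \cite[Section 5]{KM} and \cite[Section 7]{FIMR}. By H\"older's inequality,
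\[
|\mathcal B|^{12}\ll X_1^{11}\left|\sum_zv''_z\sum_\alpha\varepsilon_\alpha\rs{z}{\tau(\alpha)}_L^j\right|,
\]
where $|\varepsilon_\alpha|=1$ and $z$ runs over products of twelve of the elements $\beta$. These products lie in a cube of side $O(X_2^3)$ in $\OO_M$, and $v''_z\ll X_2^\epsilon$ by the divisor bound. The Cauchy--Schwarz inequality gives
\[
|\mathcal B|^{24}\ll X_1^{22}X_2^{12+\epsilon}\sum_{\alpha_1,\alpha_2}\left|\sum_z\rs{z}{\tau(\alpha_1)}_L^j\overline{\rs{z}{\tau(\alpha_2)}_L^j}\right|,
\]
where $z$ now runs over the whole cube. The summand is periodic modulo $m:=|\Norm(\alpha_1\alpha_2)|\ll X_1^2$.

Suppose that some prime $\ell$ divides $m$ exactly once. Then $\ell\nmid2q$, and the only prime above $\ell$ dividing $\alpha_1\alpha_2$ has degree one. By Lemma~\ref{degone} and the Chinese remainder theorem, the complete sum modulo $m$ vanishes. So the sum over $z$ is $O(mX_2^9)=O(X_1^2X_2^9)$. For the remaining pairs $m$ is squarefull. There are $O(X_1^{1+\epsilon})$ of these, and we bound their sums by $O(X_2^{12})$. Hence
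\[
|\mathcal B|^{24}\ll X_1^{22}X_2^{12+\epsilon}\left(X_1X_2^{12}+X_1^4X_2^9\right)\ll X_1^{23}X_2^{24+\epsilon}.
\]
This gives $\mathcal B\ll X_1^{23/24}X_2^{1+\epsilon}$, which proves Proposition~\ref{typeII} and completes the proof of Theorem~\ref{mainThm}.

\end{document}
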